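\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=green]{hyperref}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sublevel sets of arbitrary topology]{Sublevel sets of arbitrary topology for the complex Monge-Amp\`ere equation on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Zhang and Zhou proved that the solution of $\det(u_{i\bar j})=1$ with zero boundary values on a strictly convex domain in $\C^2$ is power convex, and asked what happens in $\C^n$. We show that in high dimensions even the topological consequences of convexity are lost. In every sufficiently large dimension, the solution on a smooth uniformly convex domain can have arbitrarily many local minima. Moreover, every finite simplicial complex is homotopy equivalent to a sublevel set of such a solution in some dimension. The same is true for the real and complex $k$-Hessian equations with $k$ large. The proof rests on the failure of the Brunn-Minkowski inequality for the minimum value of the solution to the real Monge-Amp\`ere equation.
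\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main result}

The torsion function of a bounded convex domain has a concave square root. This was discovered by Makar-Limanov \cite{ML} in the plane, and it is true in all dimensions \cite{Kaw,Ken,KL}. In particular the torsion function has a single critical point, and its superlevel sets are balls from the point of view of topology.

A natural fully nonlinear counterpart of the torsion problem is
\begin{equation}\label{CMA}
\begin{cases}
\det(u_{i\bar j})=1 & \mathrm{in}\ \Omega\subset\C^n,\\
u=0 & \mathrm{on}\ \partial\Omega.
\end{cases}
\end{equation}
Throughout the paper, a \emph{smooth uniformly convex domain} is a bounded convex domain whose boundary is $C^\infty$ and has positive principal curvatures. On such a domain, \eqref{CMA} has a unique plurisubharmonic solution $u\in C^\infty(\bar\Omega)$ by Caffarelli, Kohn, Nirenberg and Spruck \cite{CKNS}. Zhang and Zhou \cite{ZZ} proved that $-\sqrt{-u}$ is strictly convex when $n=2$, and asked whether power convexity holds for $n\geq3$.

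Behind this question lies a more basic one: how much of the shape of $\Omega$ does the solution inherit? Even without convexity, one would expect $u$ to have only one minimum point and contractible sublevel sets. We prove that in high dimensions the convexity of $\Omega$ puts no restriction on the homotopy type of a sublevel set.

\begin{theorem}\label{Main}
For every integer $d\geq1$ there is an integer $n_0(d)$ with the following property. Let $n\geq n_0(d)$, and let $D\subset\R^d$ be the closure of a nonempty bounded open set with smooth boundary. Then there is a smooth uniformly convex domain $\Omega\subset\C^n$ such that the solution $u$ of \eqref{CMA} has a regular value $c<0$ for which $\{u\leq c\}$ is homotopy equivalent to $D$.
\end{theorem}

The set $D$ need not be connected, and $n_0(d)$ does not depend on $D$.

\begin{corollary}\label{Cor}
{\rm(a)} Let $n\geq n_0(1)$. For every $N\geq1$ there is a smooth uniformly convex domain in $\C^n$ on which the solution of \eqref{CMA} has a sublevel set with exactly $N$ components, and hence at least $N$ local minima.

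{\rm(b)} Every nonempty finite simplicial complex is homotopy equivalent to a sublevel set of the solution of \eqref{CMA} on a smooth uniformly convex domain in $\C^n$, for each sufficiently large $n$.
\end{corollary}

Thus the answer to the question in \cite{ZZ} is negative for $n\geq n_0(1)$, and it remains negative if the power is replaced by any strictly increasing function of $u$. The same construction applies to Hessian equations.

\begin{theorem}\label{Hessian}
Let $k\geq n_0(d)$. The conclusion of Theorem \ref{Main} holds for the admissible solution with zero boundary values of
\begin{enumerate}
\item[(a)] the complex equation $\sigma_k(u_{i\bar j})=1$ in $\C^n$, for every $n\geq k$;
\item[(b)] the real equation $\sigma_k(\nabla^2u)=1$ in $\R^n$, for every $n\geq k+d$.
\end{enumerate}
\end{theorem}

For $d=1$, part (b) covers every $n>k$. This range cannot be enlarged, since admissible solutions are convex when $n=k$.

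These results come from a property of the real Monge-Amp\`ere equation. For a bounded convex domain $K\subset\R^k$, let $u_K$ be the convex solution of
\begin{equation}\label{RMA}
\det\nabla^2u_K=1\quad\mathrm{in}\ K,\qquad u_K=0\quad\mathrm{on}\ \partial K.
\end{equation}
We call $M(K)=-\min u_K$ the \emph{depth} of $K$. It is homogeneous of degree two, so the Brunn-Minkowski inequality for $M$ would assert that $M^{1/2}$ is concave under Minkowski addition. For the maximum of the torsion function the corresponding inequality is true \cite{Bor,Col}. For $M$, even its weakest form is false.

\begin{theorem}\label{BM}
For every $k\geq n_0(1)$ there are bounded convex domains $K^+,K^-\subset\R^k$ such that
$$M\Big(\frac{K^++K^-}{2}\Big)<\min\{M(K^+),M(K^-)\}.$$
\end{theorem}

\begin{remark}
We do not compute $n_0(d)$, and our method says nothing about the dimensions $3\leq n<n_0(1)$. By \cite{ZZ}, Corollary \ref{Cor}(a) is false for $n=2$.
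\end{remark}

\subsection{Previous works}

There are three main methods for proving convexity of solutions. They are the concavity maximum principle of Korevaar \cite{Kor}, Kennington \cite{Ken} and Kawohl \cite{Kaw}, the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}, and the constant rank theorem of Caffarelli and Friedman \cite{CF}, Korevaar and Lewis \cite{KL}, and Bian and Guan \cite{BG}.

For Hessian equations, the positive results concern operators of degree two. Ma and Xu \cite{MX}, Liu, Ma and Xu \cite{LMX}, and Salani \cite{Sal12} treated $\sigma_2$ in $\R^3$. Recently Li, Ma and Salani \cite{LMS} and Li, Ma, Qiu and Salani \cite{LMQS} treated $\sigma_2$ in $\R^n$. On the complex side, problem \eqref{CMA} in $\C^2$ was studied in \cite{ZZ} and by Chen, Hu and Sheng \cite{CHS}. Chen, Li and Ma \cite{CLM} proved log-concavity of the first eigenfunction of the complex $\sigma_2$ operator. In arbitrary dimension, Hu and Sheng \cite{HS} proved convexity of the potential of the complete K\"ahler-Einstein metric. For the real Monge-Amp\`ere operator, the Brunn-Minkowski inequality holds for the eigenvalue \cite{Sal05} and for the energy \cite{Har}, in contrast with Theorem \ref{BM}.

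Nonconvex level sets on convex domains occur for the mean curvature equation \cite{Wang} and for some semilinear equations \cite{HNS}; see also \cite{LMQS} for Hessian equations. Uniqueness of the critical point is a more robust property than convexity. Cabr\'e and Chanillo \cite{CC} proved it for positive semi-stable solutions of $-\Delta u=f(u)$ with $f\geq0$ on planar domains of positive curvature. Gladiali and Grossi \cite{GG} produced stable solutions with many maxima on long domains close to a strip, but those domains are not convex. We know of no earlier example in which the solution of \eqref{CMA}, or of a $k$-Hessian equation with constant right-hand side, has two critical points on a convex domain.

\subsection{Strategy of the proof}

Let $K_t\subset\R^k$ depend on a parameter $t$ in such a way that $\{(t,X):X\in K_t\}$ is convex. Stretch this set by a large factor in the $t$-directions. In the complex case these directions include all the imaginary ones. The solution on the stretched domain is close to $u_{K_t}(X)$, so its sublevel sets have the homotopy type of the superlevel sets of $t\mapsto M(K_t)$. Such reductions on long domains are classical. The difficulty is to find a family for which $M(K_t)$ has complicated superlevel sets.

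Write $k=m+1$ and $X=(x,y)\in\R\times\R^m$, and put $s=(1-|y|^2)/2$. The model domain is the solid paraboloid
$$P=\{0<x<s\}.$$
For a function $v(x,s)$ with $v_s$ close to $-1$ and for $m$ large, the equation $\det\nabla^2v=1$ is close to
\begin{equation}\label{logdiff}
m(1+v_s)=\log v_{xx}.
\end{equation}
This is an integrated form of the logarithmic diffusion equation, with $s$ as time. The use of a high-dimensional radial variable as time is a known device; see \cite{Dav}. It is also known that one-dimensional logarithmic diffusion is sensitive to data prescribed at spatial infinity \cite{RV}. These facts only motivate our barriers and are not used in the proofs.

The minimum of the solution lies at distance of order $1/m$ from the flat base of $P$. The distant part of the domain acts on it through an upper bound for the slope $v_x$. If the domain reaches the distance $x=x_0$ for $s>s_0$, then the slope at these times is at most about $s_0/x_0$. For $P$ all these bounds are equal to $1$, and only the smallest bound matters. Consequently a distant dent in $P$ is not felt at order $1/m$, while a distant bump is. A perturbation of $P$ which changes sign therefore increases the depth, and so does the opposite perturbation. This proves Theorem \ref{BM}.

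With $d$ independent perturbations we obtain a domain at which the second variation of $M^{1/2}$ is positive definite in $d$ directions. We may still add any concave function of $t$ by dilating the sections. Every smooth function with small Hessian is the sum of the given positive quadratic form and a concave function. Hence $M(K_t)$ can be prescribed freely on a small scale.

Section \ref{S2} collects the preliminaries. In Section \ref{S3} we prove the two estimates for the depth, and in Section \ref{S4} we use them to construct families with prescribed depth. The passage to Hessian equations on long domains is carried out in Section \ref{S5}.

\section{Notation and Preliminaries}\label{S2}

\subsection{Hessian operators with slow variables}\label{S21}

Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. In the real case we write $H[u]=\nabla^2u$, and in the complex case $H[u]=(4u_{i\bar j})$. In both cases we set
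$$\F[u]=\sigma_k(H[u]),$$
and we call $u$ \emph{admissible} if the eigenvalues of $H[u]$ lie in $\Gamma_k$. In the complex case, if $\F[u]=1$, then $4u$ solves the equation in Theorem \ref{Hessian}(a). So it is enough to study $\F$.

On a smooth uniformly convex domain, the equation $\F[u]=1$ has a unique admissible solution which is smooth up to the boundary and vanishes there \cite{CKNS,CNS3,Li}. We also use the comparison principle: if $u,v$ are admissible on a bounded open set, $\F[v]\geq\F[u]$, and $v\leq u$ on the boundary, then $v\leq u$.

We split the real coordinates as $(X,Y)\in\R^k\times\R^p$. In the real case $X$ consists of the first $k$ coordinates and $p=n-k$. In the complex case $X=(\mathrm{Re}\,z_1,\dots,\mathrm{Re}\,z_k)$, the vector $Y$ consists of all remaining real coordinates, and $p=2n-k$.

\begin{lemma}\label{slow}
Let $\psi(t,X)$ be smooth on a compact subset of $\R^p\times\R^k$, with $\nabla_X^2\psi>0$, and let $U(X,Y)=\psi(\eps Y,X)$. Then $U$ is admissible for small $\eps$, and
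$$\F[U]=\det\nabla_X^2\psi+\eps^2R,$$
where $R$ is a universal polynomial in $\eps$ and the second derivatives of $\psi$.
\end{lemma}

\begin{proof}
We have
$$H[U]=\begin{pmatrix}\nabla_X^2\psi+\sqrt{-1}\,\eps J+O(\eps^2)&O(\eps)\\ O(\eps)&O(\eps^2)\end{pmatrix},$$
where $J$ is real and skew-symmetric, and $J=0$ in the real case. At $\eps=0$ the eigenvalues belong to the open cone $\Gamma_k$. Every principal $k\times k$ minor other than the leading one is $O(\eps^2)$. The term of order $\eps$ in the leading minor vanishes, because the cofactor matrix of $\nabla_X^2\psi$ is symmetric.
\end{proof}

The next lemma is a consequence of Savin's theorem on small perturbation solutions \cite{Sav}. That theorem reads as follows. Suppose that $G(A,X)$ is nondecreasing in the symmetric matrix $A$, that $G(0,X)=0$, and that $G$ is $C^2$ and uniformly elliptic for $|A|\leq\delta$. Then every solution of $G(\nabla^2e,X)=0$ in $B_1$ with sufficiently small $L^\infty$ norm satisfies $\|e\|_{C^{2,\alpha}(B_{1/2})}\leq\delta$. The required smallness depends only on the dimension, $\alpha$, $\delta$, the ellipticity constants and the $C^2$ norm of $G$.

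\begin{lemma}\label{gradient}
Let $B$ be a ball of radius $r$. Let $U\in C^\infty(\bar B)$ satisfy $\|U\|_{C^6}\leq A$, and suppose that the eigenvalues of $H[U]$ lie in a compact set $\mathcal C\subset\Gamma_k$. There are $\delta_0,C>0$, depending only on $n,k,r,A,\mathcal C$, such that the following holds. If $u$ is a smooth admissible solution of $\F[u]=1$ in $B$ and
$$\|\F[U]-1\|_{C^3(\bar B)}+\|u-U\|_{L^\infty(B)}\leq\delta\leq\delta_0,$$
then $|\nabla(u-U)|\leq C\delta$ at the center of $B$.
\end{lemma}

\begin{proof}
The linearization of $\F$ at $U$ is uniformly elliptic. The inverse function theorem gives an admissible $U'$ with $\F[U']=1$ in $B$, $U'=U$ on $\partial B$, and $\|U'-U\|_{C^{4,\alpha}}\leq C\delta$. Extend $\F$ by zero to nonadmissible Hessians. The extended operator is nondecreasing, so Savin's theorem applies to $e=u-U'$. It shows that $e$ is bounded in $C^{2,\alpha}$ on the half ball, with Hessian as small as we wish. There $e$ solves a homogeneous linear uniformly elliptic equation with H\"older coefficients. The Schauder estimate gives $|\nabla e|\leq C\|e\|_{L^\infty}\leq C\delta$ at the center.
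\end{proof}

\subsection{The depth of a convex domain}\label{S22}

For every bounded convex domain $K\subset\R^k$, problem \eqref{RMA} has a unique convex solution $u_K\in C^\infty(K)\cap C(\bar K)$; see \cite{CY,Fig}. By comparison and scaling,
\begin{equation}\label{mono}
K\subset K'\ \Longrightarrow\ u_{K'}\leq u_K\ \ \mathrm{in}\ K,\qquad M(\lambda K+a)=\lambda^2M(K).
\end{equation}
It follows that $M$ is increasing and is continuous for the Hausdorff distance. If $h$ is the support function of $K$, we also write $M(h)$ for $M(K)$.

By a \emph{smooth family} we mean a family of smooth uniformly convex domains $K_t$ whose support functions $h_t(\theta)$ are smooth in $(t,\theta)$. For such a family, $u_{K_t}$ is smooth up to the boundary with positive definite Hessian \cite{CNS1}. By the implicit function theorem, $u_{K_t}(X)$ is smooth in $(t,X)$ up to the boundary. The minimum point of $u_{K_t}$ and the depth $M(K_t)$ are then smooth in $t$.

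\subsection{Rotationally symmetric functions}

Let $k=m+1$ with $m\geq2$. As in the introduction, we write $X=(x,y)\in\R\times\R^m$ and $s=(1-|y|^2)/2$. Let $v=v(x,s)$ and $a=-v_s$. Then $\nabla^2v$ is orthogonally equivalent to the direct sum of $aI_{m-1}$ and
$$\begin{pmatrix}v_{xx}&-|y|v_{xs}\\-|y|v_{xs}&a+|y|^2v_{ss}\end{pmatrix}.$$
In particular,
\begin{equation}\label{det}
\det\nabla^2v=a^{m-1}\big[v_{xx}(a+|y|^2v_{ss})-|y|^2v_{xs}^2\big].
\end{equation}

The last lemma of this section expresses that one thin direction costs little when $k$ is large.

\begin{lemma}\label{cyl}
Let $0\leq s_1<1/2$ and $0<r\leq1$. If $K$ contains the cylinder $\{|x-x_1|<r,\ s>s_1\}$, then
$$u_K(x_1,y)\leq s_1-s+\big(1-r^{2/k}\big)\qquad\text{whenever } s>s_1.$$
\end{lemma}

\begin{proof}
Let $R^2=1-2s_1\leq1$. The cylinder contains the ellipsoid $(x-x_1)^2/r^2+|y|^2/R^2<1$, on which the solution of \eqref{RMA} is
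$$\frac12(rR^m)^{2/k}\Big(\frac{(x-x_1)^2}{r^2}+\frac{|y|^2}{R^2}-1\Big).$$
At $x=x_1$ this equals $(r/R)^{2/k}(s_1-s)\leq r^{2/k}(s_1-s)$. Now use \eqref{mono} and $s-s_1\leq1$.
\end{proof}

\section{Estimates for the depth in high dimensions}\label{S3}

In this section $m\to\infty$. The constants in $O(\cdot)$ and $o(\cdot)$ do not depend on $m$, on the point, or on the domain. We put
$$\mu_m=\frac12-\frac{1+\log m}{2m},\qquad\lambda=1+m^{-5/4},\qquad S=s+m^{-1/2}.$$
Note that $\lambda=1+o(1/m)$, whereas
\begin{equation}\label{lambda}
\lambda^k\geq1+m^{-1/4}.
\end{equation}
Both barriers are built from the function
$$E(x,S)=S\ell-S,\qquad\text{where}\quad\ell=\log\frac{2S}{mx^2}.$$
Its derivatives are
\begin{equation}\label{E}
E_S=\ell,\quad E_x=-\frac{2S}{x},\quad E_{xx}=me^\ell,\quad E_{xS}=-\frac2x,\quad E_{SS}=\frac1S.
\end{equation}
Thus $bx-s+E/m$ solves \eqref{logdiff} for every constant $b$.

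\subsection{An upper bound for the paraboloid}

\begin{proposition}\label{upper}
The paraboloid $P=\{0<x<s\}\subset\R^{m+1}$ satisfies
$$M(P)\leq\mu_m+o(1/m).$$
\end{proposition}

\begin{proof}
Let $b=1-m^{-1/2}$. For $0\leq x,s\leq1/2$ define
$$v=bx-s+\frac1mE(x+m^{-2},S).$$
In this proof $\ell$ is also evaluated at $(x+m^{-2},S)$, so $|\ell|\leq5\log m$ for large $m$. By \eqref{E},
$$v_{xx}=e^\ell,\qquad a=1-\frac\ell m,\qquad v_{ss}=\frac1{mS},\qquad\frac{v_{xs}^2}{v_{xx}}=\frac2{mS}.$$
Since $mS\geq m^{1/2}$, formula \eqref{det} gives
$$\det\nabla^2v=e^\ell\Big(1-\frac\ell m\Big)^{m-1}\Big(1-\frac\ell m-\frac{|y|^2}{mS}\Big)=1+O(m^{-1/2}).$$
Also $a>0$ and $v_{xx}>0$, so $v$ is convex on $P$. By \eqref{lambda}, $\det\nabla^2(\lambda v)\geq1$ for large $m$.

On $\bar P$ we have $bx-s\leq-m^{-1/2}s$ and $|E|\leq6S\log m$. Hence
$$v\leq-m^{-1/2}s+\frac{6(s+m^{-1/2})\log m}{m}\leq6m^{-3/2}\log m$$
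for large $m$. The comparison principle yields $u_P\geq\lambda v-o(1/m)$. As $v$ is bounded, we obtain $u_P\geq v-o(1/m)$.

It remains to minimize $v$. Since $v_s=-a<0$, we may take $s=1/2$, so that $S=S_0:=1/2+m^{-1/2}$. As a function of $x'=x+m^{-2}>0$, the resulting expression is smallest at $x'=2S_0/(mb)$. Therefore
$$v\geq-\frac12-\frac1{m^2}+\frac{S_0}{m}\big(1+\log m-\log(2S_0)+2\log b\big)=-\mu_m+o(1/m).\qedhere$$
\end{proof}

\subsection{A lower bound for domains with a bump}

The next proposition is the main estimate of the paper. The domain is required to contain only a slice of $P$ near its base, together with one cylinder which protrudes from $P$.

\begin{proposition}\label{lower}
For every $\gamma\in(0,1/10]$ there are $c>0$ and $m_0$ with the following property. Let $m\geq m_0$ and $s_0\in[3/8,15/32]$. If a bounded convex domain $K\subset\R^{m+1}$ contains the two sets
\begin{equation}\label{contain}
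P\cap\{x<1/5\}\qquad\text{and}\qquad\{0<x<s_0+2\gamma,\ s>s_0\},
\end{equation}
then
$$M(K)\geq\mu_m+\frac cm.$$
\end{proposition}

\begin{proof}
We first construct a correction term which depends only on $\gamma$. Let
$$\Xi=\frac4\gamma,\qquad S_1=\frac{12}{25},\qquad\zeta_*=\log\Xi+2.$$
Choose a smooth function $\omega:\R\to[0,1]$ with $\omega=1$ on $(-\infty,\log\Xi]$ and $\omega=0$ on $[\log\Xi+1,\infty)$. For $\xi>0$ and $0<S\leq1$, put $\zeta=\log\xi$ and $\tau=\frac12\log(S/S_1)$, and define
$$w(\xi,S)=\begin{cases}\omega(\zeta)\,\tau^{-1/2}\exp\Big(-\dfrac{(\zeta-\zeta_*-\tau)^2}{4\tau}\Big)&\mathrm{if}\ S>S_1,\\[6pt]0&\mathrm{if}\ S\leq S_1.\end{cases}$$
For $\tau>0$ we have $\zeta-\zeta_*-\tau\leq-1$ on the support of $\omega$. Hence $w$ is smooth, and the Gaussian decay shows that $w$, $w_\xi$ and $w_{SS}$ are bounded. Where $\omega=1$, the function $w$ is a heat kernel with drift and satisfies $w_\tau=w_{\zeta\zeta}-w_\zeta$. In other words,
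\begin{equation}\label{heat}
\xi^2w_{\xi\xi}=2Sw_S\qquad\mathrm{if}\ \ \xi\leq\Xi\ \ \mathrm{or}\ \ S\leq S_1.
\end{equation}
Since $S_1<1/2$, we have $w(1,1/2)>0$. Fix $\beta>0$ so small that
\begin{equation}\label{beta}
\beta\sup|w_\xi|\leq\frac\gamma2,\qquad\eta:=\frac\beta2\,w(1,1/2)\leq1.
\end{equation}

Let $u=u_K$. On the set
$$Q=\{0<x<1/10,\ s>x\}\subset K$$
we compare $\lambda u$ with
$$V=(1+\eta)x-s+\frac1mE(x,S)-\frac\beta m\,w(mx,S).$$
Since $x\leq1$ and $S\geq m^{-1/2}$, for large $m$ we have
\begin{equation}\label{Elow}
E(x,S)\geq-2S\log m,\qquad\text{and hence}\qquad V\geq(1+\eta)x-s-o(1).
\end{equation}

\medskip
\textbf{Claim.} For large $m$, we have $\lambda u-V\leq\delta_m:=2m^{-3/2}\log m$ in $Q$.
\medskip

Assume the Claim, and evaluate $V$ at $x=1/m$, $y=0$. There $E=(\log m-1)/2+o(1)$ and $\beta w=2\eta+o(1)$. So
$$V=\frac{1+\eta}m-\frac12+\frac{\log m-1}{2m}-\frac{2\eta}m+o(1/m)=-\mu_m-\frac{\eta}m+o(1/m).$$
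At this point $u\leq(V+\delta_m)/\lambda=-\mu_m-\eta/m+o(1/m)$. The proposition follows with $c=\eta/2$.
\end{proof}

\textbf{Proof of the Claim.} We examine the three parts of $\partial Q$, and then exclude an interior maximum.

\smallskip
$\bullet$ \emph{The base.} As $x\to0$, we have $V\to+\infty$ uniformly in $y$, because $S\geq m^{-1/2}$.

\smallskip
$\bullet$ \emph{The side $s=x$.} Here $S<S_1$, so $w=0$. By the first inequality in \eqref{Elow},
$$V\geq\eta x-\frac{2(x+m^{-1/2})\log m}m\geq-\delta_m.$$
Since $u\leq0$, we get $\lambda u-V\leq\delta_m$.

\smallskip
$\bullet$ \emph{The top $x=1/10$.} Apply Lemma \ref{cyl} with $x_1=1/10$, $r=\eta/20$ and $s_1=x_1+r$. The cylinder lies in the first set in \eqref{contain}. We obtain
$$\lambda u\leq u\leq\frac1{10}+\frac\eta{20}-s+o(1)$$
for $s>s_1$. For $s\leq s_1$ this follows from $u\leq0$. On the other hand, \eqref{Elow} gives $V\geq1/10+\eta/10-s-o(1)$. Thus $\lambda u-V<0$ on the top.

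\smallskip
Suppose that the Claim is false. Then $\lambda u-V$ has a positive maximum at an interior point $(x,y)$ of $Q$. At this point
\begin{equation}\label{touch}
\lambda u>V,\qquad\lambda u_x=V_x,\qquad\nabla^2V\geq\lambda\nabla^2u>0.
\end{equation}
Put $\xi=mx$. We show that one of the two alternatives in \eqref{heat} holds. This is the only place where the protruding cylinder is used.

Assume $S>S_1$. Since $S_1>15/32$, we have $s>s_0$ for large $m$. Let $x_0=s_0+\gamma$. Lemma \ref{cyl}, applied with $r=\gamma$ to the second set in \eqref{contain}, gives
$$\lambda u(x_0,y)\leq s_0-s+o(1).$$
By \eqref{touch} and \eqref{Elow}, we also have $\lambda u(x,y)\geq x-s-o(1)$. Now $u$ is convex in $x$, and $1/4\leq x_0-x\leq3/5$. Therefore
$$\lambda u_x(x,y)\leq\frac{s_0-x+o(1)}{x_0-x}=1-\frac{\gamma-o(1)}{x_0-x}\leq1-\gamma$$
for large $m$. On the other hand, \eqref{E} and \eqref{beta} imply
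$$V_x=1+\eta-\frac{2S}\xi-\beta w_\xi\geq1-\frac2\xi-\frac\gamma2.$$
As $V_x=\lambda u_x$, we conclude that $\xi\leq4/\gamma=\Xi$.

So the identity in \eqref{heat} is valid at the maximum point. Since $e^\ell=2mS/\xi^2$, it gives
$$V_{xx}=e^\ell-\beta m\,w_{\xi\xi}=e^\ell(1-\beta w_S).$$
Moreover,
$$a:=-V_s=1-\frac{\ell-\beta w_S}m,\qquad|V_{ss}|=\frac1m\Big|\frac1S-\beta w_{SS}\Big|\leq Cm^{-1/2}.$$
It follows that
$$V_{xx}\leq e^{\ell-\beta w_S}=e^{m(1-a)}.$$
By \eqref{touch}, both $V_{xx}$ and the eigenvalue $a$ are positive. Using \eqref{det} and the inequality $ae^{1-a}\leq1$, we find
\begin{align*}
\det\nabla^2V&\leq e^{m(1-a)}a^{m-1}\big(a+Cm^{-1/2}\big)\\
&=(ae^{1-a})^m+Cm^{-1/2}(ae^{1-a})^{m-1}e^{1-a}\leq1+eCm^{-1/2}.
\end{align*}
But \eqref{touch} and \eqref{lambda} give $\det\nabla^2V\geq\lambda^k\geq1+m^{-1/4}$. This is a contradiction for large $m$. \qed

\section{Convex families with prescribed depth}\label{S4}

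\subsection{Failure of the Brunn-Minkowski inequality}

\begin{proposition}\label{family}
For every $d\geq1$ there are $\rho_0>0$ and an integer $n_0(d)\geq d$ with the following property. For each $k\geq n_0(d)$ there are bounded convex domains $P_t\subset\R^k$, where $t\in\R^d$ and $|t|\leq2\rho_0$, such that $\{(t,X):X\in P_t\}$ is bounded and convex, all $P_t$ contain a common ball, and
\begin{equation}\label{valley}
M(P_0)<\min_{|t|=\rho_0}M(P_t).
\end{equation}
\end{proposition}

\begin{proof}
Choose linearly independent functions $\chi_1,\dots,\chi_d\in C_c^\infty((1/4,1/2))$, each with integral zero, and write $\chi=(\chi_1,\dots,\chi_d)$. For $t\neq0$ the function $t\cdot\chi$ takes a positive value. By compactness there are $\kappa,\Lambda>0$ such that
$$\max_r\ t\cdot\chi(r)\geq\kappa|t|,\qquad|\chi|\leq\Lambda,\qquad|\chi'|\leq\Lambda.$$
Fix $\rho_0>0$ with $\Lambda\rho_0\leq1/128$ and $\Lambda^2\rho_0\leq\kappa$. For $0\leq r\leq1$ define
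\begin{align}
f(t,r)&=\min_{0\leq q\leq1}\Big\{\frac{1+q^2}2-qr+t\cdot\chi(q)\Big\}\label{f1}\\
&=\frac{1-r^2}2+\min_{0\leq q\leq1}\Big\{\frac{(q-r)^2}2+t\cdot\chi(q)\Big\},\label{f2}
\end{align}
and set
$$P_t=\{(x,y)\in\R\times\R^m:\ |y|<1,\ 0<x<f(t,|y|)\},\qquad m=k-1.$$
By \eqref{f1}, $f$ is nonincreasing in $r$ and $f(t,|y|)$ is concave in $(t,y)$. So $\{(t,X):X\in P_t\}$ is convex. By \eqref{f2}, $P_0=P$.

Let $|t|\leq2\rho_0$, so that $|t\cdot\chi|\leq1/64$. If $r\geq3/4$, then $(q-r)^2/2\geq1/32$ on the support of $\chi$, and the minimum in \eqref{f2} is zero. If $r\leq3/4$, then $f(t,r)\geq7/32-1/64>1/5$. Hence
$$P\cap\{x<1/5\}\subset P_t.$$

Now let $|t|=\rho_0$, and choose $r\in(1/4,1/2)$ with $t\cdot\chi(r)\geq\kappa\rho_0$. For every $q$,
$$\frac{(q-r)^2}2+t\cdot\chi(q)\geq\kappa\rho_0+\frac{(q-r)^2}2-\Lambda\rho_0|q-r|\geq\kappa\rho_0-\frac{\Lambda^2\rho_0^2}2\geq\frac{\kappa\rho_0}2.$$
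Put $s_0=(1-r^2)/2\in[3/8,15/32]$ and $\gamma=\min\{\kappa\rho_0/4,1/10\}$. Then $f(t,r)\geq s_0+2\gamma$. Since $f$ is nonincreasing in its second variable, $P_t$ contains the second set in \eqref{contain}.

The number $\gamma$ depends only on $d$ and on the choice of $\chi$ and $\rho_0$. Propositions \ref{upper} and \ref{lower} now give, for all large $m$,
$$M(P_0)\leq\mu_m+o(1/m)<\mu_m+\frac cm\leq\min_{|t|=\rho_0}M(P_t).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{BM}]
Take $d=1$ and $K^\pm=P_{\pm\rho_0}$. By convexity, $(K^++K^-)/2\subset P_0$. The theorem follows from \eqref{mono} and \eqref{valley}.
\end{proof}

\subsection{The second variation}

From now on $d$ and $k\geq n_0(d)$ are fixed, and constants may depend on them.

\begin{proposition}\label{second}
There are a smooth uniformly convex domain in $\R^k$ with support function $h>0$, and a map $\varphi\in C^\infty(S^{k-1},\R^d)$, such that for $t\in\R^d$ near $0$
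\begin{equation}\label{N}
N(t):=M(h+t\cdot\varphi)^{1/2}=1+\mathcal Q(t)+O(|t|^3),
\end{equation}
where $\mathcal Q$ is a positive definite quadratic form.
\end{proposition}

\begin{proof}
The support functions of the domains $P_t$ are concave in $t$. Mollify them in $t$, average them over rotations close to the identity with a smooth nonnegative weight, and add a small positive constant; see \cite[Section 3.4]{Sch}. We obtain a smooth family with support functions $\tilde h_t$, defined for $t$ near $\{|t|\leq\rho_0\}$ and concave in $t$. It is as close to $P_t$ as we wish in the Hausdorff distance. So we may assume that \eqref{valley} holds for the new family.

The function $\tilde N(t)=M(\tilde h_t)^{1/2}$ is smooth. For small $\delta>0$, the minimum of $\tilde N(t)-\delta|t|^2$ over $\{|t|\leq\rho_0\}$ is attained at an interior point $t_0$. Hence $\nabla^2\tilde N(t_0)>0$.

Let $h=\tilde h_{t_0}$ and $\varphi=\nabla_t\tilde h_t|_{t=t_0}$. For small $t$, the functions $h+t\cdot\varphi$ define a smooth family. By concavity, $h+t\cdot\varphi\geq\tilde h_{t_0+t}$. Therefore $N(t)\geq\tilde N(t_0+t)$, with equality at $t=0$, and so $\nabla^2N(0)>0$. After a translation and a dilation, we may assume that $h>0$ and
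$$N(t)=1+\alpha\cdot t+\mathcal Q(t)+O(|t|^3)$$
with $\mathcal Q$ positive definite. Finally, replace $\varphi$ by $\varphi-h\alpha$. Since $M^{1/2}$ is homogeneous of degree one, this replaces $N(t)$ by
$$(1-\alpha\cdot t)\,N\Big(\frac t{1-\alpha\cdot t}\Big)=1+\mathcal Q(t)+O(|t|^3).\qedhere$$
\end{proof}

\subsection{Prescribing the depth}

\begin{proposition}\label{prescribe}
Let $p\geq d$, and let $D\subset\R^d$ be as in Theorem \ref{Main}. There are $\rho>0$ and a smooth family $K_t\subset\R^k$, where $t\in\R^p$ and $|t|\leq5\rho$, with the following properties.
\begin{enumerate}
\item[(i)] The support functions satisfy $\nabla_t^2h_t(\theta)<0$ for all $t$ and $\theta$.
\item[(ii)] The number $1$ is a regular value of $t\mapsto M(K_t)$.
\item[(iii)] The set $\{t:M(K_t)\geq1\}$ lies in $\{|t|<2\rho\}$ and is homotopy equivalent to $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
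Write $t=(t',t'')\in\R^d\times\R^{p-d}$, and take $h,\varphi,N$ from Proposition \ref{second}. For $(t',g)$ near $(0,1)$,
$$M(gh+t'\cdot\varphi)^{1/2}=g\,N(t'/g).$$
By the implicit function theorem, the equation $gN(t'/g)=T$ has a smooth solution $g=G(t',T)$ for $(t',T)$ near $(0,1)$. By \eqref{N},
$$G(t',1-|t''|^2)=1-\mathcal Q(t')-|t''|^2+O(|t|^3).$$
We can therefore fix a small $\rho>0$ such that this function has negative definite Hessian on $\{|t|\leq5\rho\}$. We also require that $gh+t'\cdot\varphi$ define a smooth family for $|t'|\leq5\rho$ and $|g-1|\leq\rho$, and that the function above differ from $1$ by at most $\rho/2$.

After a dilation, $D$ lies in the open unit ball. Choose $\Phi\in C^\infty(\R^d)$ with $\Phi\leq1$, such that $\{\Phi\geq0\}=D$, zero is a regular value of $\Phi$, and $\Phi=-1$ outside the unit ball. For $0<\delta<\rho^2$ set
$$T(t)=1-|t''|^2+\delta\,\Phi(t'/\rho),\qquad g(t)=G(t',T(t)),\qquad h_t=g(t)h+t'\cdot\varphi.$$
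If $\delta$ is small enough, then $h_t$ defines a smooth family $K_t$ and $\nabla^2g<0$ on $\{|t|\leq5\rho\}$. Since $h>0$, property (i) follows.

By construction, $M(K_t)=T(t)^2$ with $T>0$. At a point where $T=1$, either $t''\neq0$ or $\Phi(t'/\rho)=0$. In both cases $\nabla T\neq0$, which is (ii). Finally,
$$\{T\geq1\}=\{|t''|^2\leq\delta\,\Phi(t'/\rho)\}$$
lies in $\{|t'|<\rho,\ |t''|<\rho\}$ and deformation retracts onto $\rho D\times\{0\}$. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{S5}

Theorem \ref{Main} is the case $k=n$ of Theorem \ref{Hessian}(a), so we prove the two results together.

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Hessian}]
Use the coordinates $(X,Y)\in\R^k\times\R^p$ of Section \ref{S21}. In the real case $p=n-k\geq d$, and in the complex case $p=2n-k\geq k\geq d$. Let $K_t$ be the family from Proposition \ref{prescribe}, and put
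$$\K'=\{(t,X):|t|\leq5\rho,\ X\in K_t\},\qquad\bar u(t,X)=u_{K_t}(X).$$
By Section \ref{S22}, $\bar u$ is smooth on the closure of $\K'$, and $\nabla_X^2\bar u>0$ there.

\medskip
\textbf{Step 1. The model sublevel set.} Let $X_*(t)$ be the minimum point of $u_{K_t}$. At a critical point of $\bar u$ we have $X=X_*(t)$, $\bar u=-M(K_t)$ and $\nabla_tM(K_t)=0$. By (ii), $-1$ is a regular value of $\bar u$.

The fiber of $\{\bar u\leq-1\}$ over $t$ is convex. It is nonempty exactly when $M(K_t)\geq1$, and then it contains $X_*(t)$. Contracting each fiber to $X_*(t)$ and using (iii), we see that $\{\bar u\leq-1\}$ is homotopy equivalent to $D$.

\medskip
\textbf{Step 2. The domain.} The function
$$r_1(t,X)=\max_{\theta\in S^{k-1}}\big(X\cdot\theta-h_t(\theta)\big)$$
is convex and is the signed distance from $X$ to $\partial K_t$. It is smooth near the lateral boundary $\{r_1=0\}$ of $\K'$. If $\theta$ realizes the maximum, then $\nabla^2r_1$ dominates the quadratic form $-\nabla_t^2h_t(\theta)$. By (i), a null vector of $\nabla^2r_1$ has no $t$-component. If it is also tangent to $\{r_1=0\}$, it vanishes, because $K_t$ is uniformly convex. Hence $e^{r_1}-1$ has positive definite Hessian near the lateral boundary.

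Let $r_2=|t|^2/(20\rho^2)+\vartheta|X|^2-1$, where $\vartheta>0$ is so small that $r_2<0$ on the closure of $\K'\cap\{|t|\leq4\rho\}$. Take a regularized maximum of $e^{r_1}-1$ and $r_2$ with a small parameter. The set where it is negative is a smooth uniformly convex domain $\K$ with
$$\K\subset\K',\qquad\K\cap\{|t|\leq4\rho\}=\K'\cap\{|t|\leq4\rho\}.$$
For small $\eps>0$ define
$$\Omega_\eps=\{(X,Y):(\eps Y,X)\in\K\}.$$
This is a smooth uniformly convex domain in $\R^n$ or $\C^n$. Let $u$ be the admissible solution of $\F[u]=1$ in $\Omega_\eps$ with zero boundary values. We write $t=\eps Y$ and $U(X,Y)=\bar u(t,X)$.

\medskip
\textbf{Step 3. Uniform estimates.} By Lemma \ref{slow}, $U$ is admissible and $\F[U]=1+O(\eps^2)$. Also $U\leq0$ on $\partial\Omega_\eps$. For a large constant $C_1$ and small $\eps$, the comparison principle gives
\begin{equation}\label{below}
u\geq(1+C_1\eps^2)U\qquad\mathrm{in}\ \Omega_\eps.
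\end{equation}

For the opposite bound, choose a smooth function $\nu(t)\geq0$ with $\nu=0$ for $|t|\leq3\rho$ and $\nu\geq\max|\bar u|$ for $|t|=4\rho$. Let
$$W=(1-C_2\eps^2)U+\nu(\eps Y).$$
By Lemma \ref{slow}, $W$ is admissible for small $\eps$, and
$$\F[W]=(1-C_2\eps^2)^k+O(\eps^2).$$
The constant in $O(\eps^2)$ does not depend on $C_2$ as long as $C_2\eps^2\leq1/2$. So $\F[W]\leq1$ if $C_2$ is large and then $\eps$ is small. On the boundary of $\Omega_\eps\cap\{|t|<4\rho\}$ we have $W\geq0\geq u$. Hence $u\leq W$ on this set. Together with \eqref{below}, this yields
\begin{equation}\label{C0}
|u-U|\leq C\eps^2\qquad\mathrm{in}\ \Omega_\eps\cap\{|t|\leq3\rho\}.
\end{equation}

\medskip
\textbf{Step 4. The sublevel set of $u$.} Consider the compact set
$$Z=\{(t,X)\in\K':|t|\leq2\rho,\ \bar u\leq-1/2\}.$$
There is $r>0$, independent of small $\eps$, with the following property. For every point of $Z$, the closed ball of radius $r$ about the corresponding point $(X,Y)$ lies in $\Omega_\eps\cap\{|t|\leq3\rho\}$. On these balls the derivatives of $U$ are bounded independently of $\eps$, and the eigenvalues of $H[U]$ stay in a compact subset of $\Gamma_k$. By Lemma \ref{slow}, the $C^3$ norm of $\F[U]-1$ is $O(\eps^2)$. Lemma \ref{gradient} and \eqref{C0} give $|\nabla(u-U)|\leq C\eps^2$ at the centers.

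Return to the variables $(t,X)$ by setting $u_\eps(t,X)=u(X,t/\eps)$. We have proved that
\begin{equation}\label{C1}
|u_\eps-\bar u|+|\nabla_X(u_\eps-\bar u)|+|\nabla_t(u_\eps-\bar u)|\leq C\eps\qquad\mathrm{on}\ Z.
\end{equation}
By (iii), there is $c_0>0$ such that $\bar u\geq-1+2c_0$ outside the interior of $Z$. By \eqref{below}, $u_\eps\geq-1+c_0$ there for small $\eps$.

For $0\leq\tau\leq1$, let $f_\tau=(1-\tau)\bar u+\tau u_\eps$ on $\K$. All the sets $\{f_\tau\leq-1\}$ lie in the interior of $Z$. By Step 1 and \eqref{C1}, $-1$ is a regular value of every $f_\tau$ when $\eps$ is small. The isotopy lemma shows that $\{u_\eps\leq-1\}$ is diffeomorphic to $\{\bar u\leq-1\}$. Thus $-1$ is a regular value of $u$, and $\{u\leq-1\}$ is homotopy equivalent to $D$.

In the real case we take $c=-1$. In the complex case the solution of the original problem is $4u$, and we take $c=-4$.
\end{proof}

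\begin{proof}[Proof of Corollary \ref{Cor}]
For (a), apply Theorem \ref{Main} to a union $D\subset\R$ of $N$ disjoint compact intervals. The set $\{u\leq c\}$ is a compact manifold with boundary which has $N$ components, and the minimum of $u$ on each component is a local minimum. For (b), embed the complex in some $\R^d$ and let $D$ be a smooth compact regular neighborhood of it.
\end{proof}

\begin{remark}
One weak consequence of the convexity of $\Omega$ does survive in every dimension. Let $u$ solve \eqref{CMA}, let $z,z'\in\Omega$, and let $0<\tau<1$. The domain $\tau\Omega+(1-\tau)z'$ is contained in $\Omega$. Comparing the solutions on the two domains gives
$$u(\tau z+(1-\tau)z')\leq\tau^2u(z).$$
Hence the segment between two points of $\{u\leq c\}$ always lies in $\{u\leq c/4\}$. By Corollary \ref{Cor}, when $n\geq n_0(1)$ there may be no path at all between these points inside $\{u\leq c\}$.
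\end{remark}

\end{document}
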